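\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathbf e}

\title{Unirulings and irrationality of Fano schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 14E08, 14M10, secondary 14C25, 14M20}
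\keywords{Fano scheme, ruled variety, torsion order, rationality problem}

\begin{document}

\begin{abstract}
Let $X$ be a very general complex complete intersection of largest degree $d\geq3$ and let $k\geq1$. We prove that the Fano scheme of $k$-planes on $X$ is neither ruled nor retract rational as soon as its dimension is positive, except possibly for lines and planes on cubic hypersurfaces. There is no upper bound on the dimension of $X$. More precisely, every positive integer smaller than $d$ divides the degree of every uniruling.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{uniruling} of an $N$-dimensional variety $V$ over a field $K$ is a dominant rational map
\[
 Y\times_K\PP^1\dashrightarrow V,
\]
where $Y$ is a $K$-variety of dimension $N-1$. The variety $V$ is \emph{ruled} if it has a uniruling of degree $1$. If $V$ is a retract rational complex variety of positive dimension, for instance a stably rational one, then the degrees of its unirulings have greatest common divisor $1$, see Lemma~\ref{lem:retract}. A common factor of these degrees therefore obstructs both ruledness and retract rationality.

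The first non-ruled Fano hypersurfaces of large index were found by Koll\'ar \cite{Kol95}, who used Matsusaka's theorem that ruledness specializes \cite{Mat68}; see \cite{Fia26} for a recent improvement. The stable irrationality of very general hypersurfaces was shown in growing ranges of dimensions in \cite{Tot16,Sch19,LS25}, and that of complete intersections in \cite{NO22,LZ25}. For hypersurfaces, the bound on the dimension was removed by Hotchkiss \cite{Hot26} in degree at least $5$ and by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} in degree $4$.

We study the same questions for the Fano scheme $F_k(X)$ of $k$-planes on a complete intersection $X\subset\PP^n_\C$ of multidegree $(d_1,\dots,d_c)$. For general $X$, Debarre--Manivel \cite{DM98} showed that $F_k(X)$ is a Fano variety if
\begin{equation}\label{eq:fano}
 n\geq\sum_{h=1}^c\binom{k+d_h}{k+1},
\end{equation}
and that it is unirational if $n$ is large with respect to $k$ and the degrees. This raises the question whether it is (stably) rational for large $n$. For $k\geq1$, we know of no earlier irrationality result that holds for fixed $k$, fixed degrees and unbounded $n$.

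\subsection{Hypersurfaces}

Our first result answers the question for all hypersurfaces of degree at least $4$, and for linear spaces of dimension at least $3$ on cubics.

\begin{theorem}\label{thm:hyper}
Let $X\subset\PP^n_\C$ be a very general hypersurface of degree $d$ with $\dim F_k(X)>0$. Assume that $d\geq4$ and $k\geq1$, or that $d=3$ and $k\geq3$. Then the degree of every uniruling of $F_k(X)$ is divisible by $\operatorname{lcm}(1,2,\dots,d-1)$. In particular, $F_k(X)$ is not ruled, not stably rational and not retract rational.
\end{theorem}

For example, the variety of $3$-planes on a very general cubic is stably irrational whenever it has positive dimension. In contrast, stable irrationality of the very general cubic itself is known only in dimensions $1$ and $3$, see \cite{EGFS25} and the introduction of \cite{BBPZ26}. We do not settle the cases of lines and planes on cubic hypersurfaces, see Remark~\ref{rem:cubic}.

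\subsection{Complete intersections}

In higher codimension, no restriction on $k\geq1$ is needed.

\begin{theorem}\label{thm:ci}
Let $X\subset\PP^n_\C$ be a very general complete intersection of multidegree $(d_1,\dots,d_c)$, where $c\geq2$, $d_1\geq\dots\geq d_c\geq2$ and $d_1\geq3$. Let $k\geq1$ be such that $\dim F_k(X)>0$. Then the degree of every uniruling of $F_k(X)$ is divisible by $\operatorname{lcm}(1,2,\dots,d_1-1)$. In particular, $F_k(X)$ is not ruled, not stably rational and not retract rational.
\end{theorem}

The assumption $d_1\geq3$ is needed for the irrationality statements. For instance, the components of the Fano schemes of a smooth quadric are rational homogeneous spaces.

A conic bundle has a uniruling of degree at most $2$, so the two theorems have the following consequence.

\begin{corollary}
In Theorems~\ref{thm:hyper} and~\ref{thm:ci}, if one of the equations of $X$ has degree at least $4$, then $F_k(X)$ is not birational to a conic bundle.
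\end{corollary}

\subsection{Outline of the argument}

Fix an integer $m$ with $2\leq m<d_1$. We degenerate an affine chart of $F_k(X)$ to a variety that is fibred over a product $B$ of $k+1$ curves of positive genus. Unirulings specialize, and since $B$ contains no rational curves, they induce unirulings of the generic fibre over the non-closed field $\C(B)$. This generic fibre is a product of $k+1$ affine hypersurfaces of the form
\[
 P(a,w)+s\,y_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m=0,\qquad s\in\C(B).
\]
We show that its generic point defines a zero-cycle of order $m$ modulo $m$ on every non-empty open subset. This is a version with finite coefficients of having maximal essential $\CH_0$-dimension in the sense of Voisin \cite{Voi17}.

The idea of raising the dimension of an affine model step by step, while keeping track of a relative torsion order, is due to Lange--Schreieder \cite{LS25} and Lange--Zhang \cite{LZ25}. Our step is Theorem~\ref{thm:step}. Like the constructions over Laurent series fields in \cite{CT18}, it uses a new transcendental parameter for each new variable. The torus symmetry of the above equation produces this parameter from $s$ at every step, so a single parameter suffices for all $r$. The degeneration is obtained by rescaling affine coordinates with different weights, a device that is used for quartics in \cite{BBPZ26}.

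Section~\ref{sec:prelim} collects facts on Fano schemes, unirulings and torsion orders. The inductive step is proved in Section~\ref{sec:covers} and applied to explicit equations in Section~\ref{sec:examples}. Section~\ref{sec:main} contains the degeneration and the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}

All fields have characteristic $0$. A variety is an integral separated scheme of finite type over a field. We write $\CH_i(V,\Z/m)=\CH_i(V)\otimes\Z/m$. A complete intersection over $\C$ is \emph{very general} if it can be defined by forms whose coefficients are algebraically independent over $\Q$.

The standard basis of $\Z^{k+1}$ is $\ee_0,\dots,\ee_k$. For an exponent $\alpha\in\Z_{\geq0}^{k+1}$ we write $|\alpha|=\sum\alpha_i$ and $\supp\alpha=\{i:\alpha_i>0\}$. We call $\alpha$ \emph{mixed} if its support has at least two elements.

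\subsection{Fano schemes}\label{sec:fano}

Let $X\subset\PP^n$ be a general complete intersection of multidegree $(d_1,\dots,d_c)$ with $d_1\geq3$, over an algebraically closed field. If $F_k(X)$ is non-empty, then it is smooth of the expected dimension
\[
 (k+1)(n-k)-\sum_h\binom{k+d_h}{k},
\]
and it is connected if this number is positive \cite[Th\'eor\`eme 2.1]{DM98}. By adjunction, its canonical bundle is
\[
 \OO\Big(\sum_h\binom{k+d_h}{k+1}-n-1\Big)
\]
in the Pl\"ucker embedding. Hence $F_k(X)$ has no uniruling at all unless \eqref{eq:fano} holds.

\subsection{Unirulings}

In terms of fields, a uniruling of degree $D$ of a $K$-variety $V$ is an extension $M(u)/K(V)$ of degree $D$, where $K\subset M$ and $u$ is transcendental over $M$.

\begin{lemma}\label{lem:retract}
Let $V$ be a retract rational projective variety over $\C$ of dimension $N\geq1$. Then the degrees of the unirulings of $V$ have greatest common divisor $1$.
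\end{lemma}

\begin{proof}
By definition, there are non-empty open subsets $V^\circ\subset V$ and $O\subset\PP^M$ and morphisms $V^\circ\to O\to V^\circ$ whose composition is the identity. Blowing up smooth centres away from $O$, we obtain a morphism $\pi\colon P\to V$ with a rational section. So $\pi_*\colon\CH_N(P)\to\CH_N(V)=\Z$ is surjective, and it is enough to show that $\CH_N(P)$ is generated by ruled subvarieties.

This is true for $\PP^M$. Assume that it holds for a smooth projective variety $P'$, and let $P''\to P'$ be the blow-up of a smooth centre $Z$, with exceptional divisor $p\colon E\to Z$. Every subvariety of $P'$ is the birational image of a subvariety of $P''$. By the blow-up formula \cite[\S6.7]{Ful98}, each class in the kernel of $\CH_N(P'')\to\CH_N(P')$ is supported on $p^{-1}(Z')$ for a closed subset $Z'\subset Z$ with $\dim Z'<N$. Stratify $Z'$ so that $p$ is trivial over each stratum. This shows that $\CH_N(p^{-1}(Z'))$ is generated by closures of varieties $S\times\PP^j$ with $S\subset Z'$. Here $j\geq1$, so these varieties are ruled.
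\end{proof}

The next lemma is the usual proof of Matsusaka's theorem, with the degree taken into account.

\begin{lemma}\label{lem:matsusaka}
Let $K=\C((t))$ and let $V$ be a $K$-variety. Let $v$ be a discrete valuation of $K(V)$ which extends the $t$-adic valuation and whose residue field is the function field of a complex variety $V_0$ with $\dim V_0=\dim V$. Then the degree of any uniruling of $V$ is an integer combination of degrees of unirulings of $V_0$.
\end{lemma}

\begin{proof}
Let $M(u)/K(V)$ be a uniruling of degree $D$. Then $D=\sum_w e_wf_w$, where $w$ runs through the extensions of $v$ to $M(u)$, $e_w$ is the ramification index and $f_w=[\kappa(w):\C(V_0)]$. The residue field $\kappa$ of $w|_M$ has transcendence degree at most $\operatorname{trdeg}_KM=\dim V-1$ over $\C$. Hence $\kappa(w)/\kappa$ is transcendental. In this situation, the ruled residue theorem \cite{Ohm83} says that $\kappa(w)$ is a simple transcendental extension of a finite extension of $\kappa$. So $\kappa(w)/\C(V_0)$ is a uniruling of degree $f_w$.
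\end{proof}

\subsection{Relative torsion orders}

Let $V$ be a geometrically integral $K$-variety. Its generic point defines a $K(V)$-point $\delta_V$ of every non-empty open subset $U\subset V$. The order of $\delta_V$ in $\CH_0(U_{K(V)},\Z/m)$ is the relative torsion order $\Tor^{\Z/m}(V,V\setminus U)$ of \cite{LS25}. Once $m$ is fixed, we say that $e\delta_V$ \emph{vanishes on} $U$ if this order divides the integer $e$. Vanishing is preserved by shrinking $U$ and by extending $K$.

\begin{definition}
The variety $V$ is \emph{$m$-essential} if $\Tor^{\Z/m}(V,W)=m$ for every closed subset $W\subsetneq V$.
\end{definition}

This is a birational property of $V$.

\begin{lemma}\label{lem:essential}
The degree of every uniruling of an $m$-essential variety $V$ is divisible by $m$.
\end{lemma}

\begin{proof}
A uniruling of degree $D$ restricts to a finite flat morphism $\varphi\colon U'\to U$ between non-empty open subsets $U'\subset Y\times\A^1$ and $U\subset V$. As $\CH_0(U'_L)=0$ for every field extension $L/K$, we get $D\delta_V=\varphi_*\varphi^*\delta_V=0$ on $U$.
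\end{proof}

\begin{lemma}\label{lem:specialize}
Let $V$ be a geometrically integral $K$-variety and let $e\in\Z$.
\begin{enumerate}[label=(\alph*)]
\item Assume that $V$ is affine. Let $R\supset K$ be a discrete valuation ring with residue field $K$ and fraction field $K'$, and let $g\in\OO(V)\otimes_KR$ have non-zero reduction $\bar g\in\OO(V)$. If $e\delta$ vanishes on $\{g\neq0\}\subset V_{K'}$, then $e\delta_V$ vanishes on $\{\bar g\neq0\}$. In particular, $V_{K'}$ is $m$-essential if $V$ is.
\item Assume that $V$ is smooth and that $e\delta_V$ vanishes on $V$. Then $e[p]=0$ in $\CH_0(V_L,\Z/m)$ for every field extension $L/K$ and every $p\in V(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the specialization map on Chow groups over a discrete valuation ring \cite[\S20.3]{Ful98}. It requires no properness, and it takes the generic point of a section to its special point.

For (a), apply it to the scheme $\{g\neq0\}$ over the local ring of $V_R$ at the generic point of the special fibre; compare \cite[Lemma 3.8]{LS25}. For (b), we may assume $L=K$. Near $p$, choose a flag of smooth subvarieties $V=V_0\supset V_1\supset\dots\supset V_N=\{p\}$, each a divisor in the previous one. Then specialize successively over the rings $\OO_{V_i,V_{i+1}}$ in the constant family with fibre $V$.
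\end{proof}

\section{Twisted cyclic covers}\label{sec:covers}

The following theorem raises the dimension of an $m$-essential variety by one, at the cost of one parameter in the ground field.

\begin{theorem}\label{thm:step}
Let $m,p\geq2$ and let $Z$ be a smooth, geometrically integral, affine $K$-variety. Let $f,u\in\OO(Z\times\A^p)$ be such that the scheme $Y=\{f=0\}$ is a geometrically integral hypersurface and $u|_Y\neq0$. If $Y$ is $m$-essential over $K$, then
\[
 V=\{f+t\,u\,y^m=0,\ u\neq0\}\subset(Z\times\A^p\times\A^1_y)_{K(t)}
\]
is $m$-essential over $K(t)$.
\end{theorem}

\begin{proof}
The variety $V$ is geometrically integral because $f/u$ has a simple zero along $Y$. Assume that $e\delta_V$ vanishes on a non-empty open subset of $V$. We show that $e\delta_Y$ vanishes on a non-empty open subset of $Y$, which implies $m\mid e$.

\smallskip
\textbf{Step 1.} We first make the open subset independent of $t$. Since $V$ is finite over $\{u\neq0\}$, we may assume that the open subset is $\{g\neq0\}$ for some $g\in\OO(Z\times\A^p)[t]$. Dividing by a power of $t$, we may assume $g_0:=g(0)\neq0$. Extend scalars along
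\[
 K(t)\longrightarrow K(t)(\tau),\qquad t\longmapsto t\tau^m.
\]
The substitution $y\mapsto\tau^{-1}y$ identifies the result with the constant extension $V\times_{K(t)}K(t)(\tau)$, and the open subset with $\{g(t\tau^m)\neq0\}$. Lemma~\ref{lem:specialize}(a) at $\tau=0$ shows that $e\delta_V$ vanishes on $\{g_0\neq0\}$.

Let $A\subset Z\times\A^p$ be the complement of $\{u=0\}$, of the singular locus of $Y$, and of the components of $\{g_0=0\}$ other than $Y$. Then $A$ meets $Y$. We replace $Y$ by $Y\cap A$ and $V$ by the preimage of $A$. Now $V$ is smooth, it contains $Y_{K(t)}$ as the divisor $\{y=0\}$, and $e\delta_V$ vanishes on the complement of this divisor.

\smallskip
\textbf{Step 2.} Next we extend the vanishing across $\{y=0\}$. Let $L$ be the function field of $V$. By the localization sequence, $e\delta_V$ is the push-forward of a class $z\in\CH_0(Y_L,\Z/m)$. The equation of $V$ gives $t=-f/(uy^m)$, so $L=K(A)(y)$ is purely transcendental over $K(Z)$. By homotopy invariance and localization \cite[\S\S1.8--1.9]{Ful98}, the map
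\[
 \CH_0(Y_{K(Z)})\longrightarrow\CH_0(Y_L)
\]
is surjective. Hence $z$ can be represented by a cycle on $W_L$, where $W\subset Y$ is closed and $\dim W\leq\dim Z$. As $\dim Y=\dim Z+p-1$, we have $W\neq Y$. We remove $W$ from $A$ and shrink $Y$ and $V$ accordingly. Then $e\delta_V$ vanishes on all of $V$.

Put $E=K(Y)$ and consider the $E(t)$-point $(\delta_Y,0)$ of $V$. Lemma~\ref{lem:specialize}(b) gives
\begin{equation}\label{eq:point}
 e\,[(\delta_Y,0)]=0\quad\text{in }\CH_0(V_{E(t)},\Z/m).
\end{equation}

\smallskip
\textbf{Step 3.} Finally we specialize $t$ to $0$. The $E$-variety
\[
 \mathcal V=\{f\eta^m+t\,u\,y^m=0\}\subset A_E\times\A^1_t\times\PP^1_{[y:\eta]}
\]
has generic fibre $V_{E(t)}$ over $\A^1_t$. Its fibre over $t=0$ is the Cartier divisor $mM+P$, where
\[
 M=\{\eta=0\}\cong A_E\qquad\text{and}\qquad P=\{t=f=0\}\cong Y_E\times\PP^1.
\]
Indeed, on the chart $y=1$ we have $t=-f\eta^m/u$, and on the chart $\eta=1$ the equation $t=0$ defines $P$. Intersecting with $P$ and pushing forward along $P\to Y_E$ gives a homomorphism
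\[
 \psi\colon\CH_1(\mathcal V)\longrightarrow\CH_0(Y_E,\Z/m).
\]
It vanishes on every curve in a closed fibre of $\mathcal V\to\A^1_t$:
\begin{itemize}
\item curves in fibres over $t\neq0$ are disjoint from $P$;
\item curves in $M$ are rationally trivial, since $\CH_1(Z_E\times\A^p)=0$ for $p\geq2$;
\item on curves in $P$, the intersection with $P$ is divisible by $m$, since $\OO(P)\cong\OO(-mM)$.
\end{itemize}
Hence $\psi$ factors through $\CH_0(V_{E(t)},\Z/m)$. The closure of the point $(\delta_Y,0)$ is the section $\{\delta_Y\}\times\A^1_t\times\{[0:1]\}$, which $\psi$ maps to $\delta_Y$. By \eqref{eq:point}, the class $e\delta_Y$ vanishes on $Y$.
\end{proof}

\section{Base examples}\label{sec:examples}

From now on, we fix integers $m\geq2$ and $k\geq1$ and a transcendental number $\lambda\in\C$. We put
\[
 P(a,w)=a^m-w(w-1)(w-\lambda)^{m-1}.
\]

\subsection{Products of curves}

The induction starts with a product of curves. The non-vanishing in the following proof is Gabber's specialization argument \cite[Appendix]{CT02}.

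\begin{lemma}\label{lem:curves}
Let $C$ be the smooth projective model of $\{P=0\}\subset\A^2_\C$. Then $C^{k+1}$ is $m$-essential over every field $K\supset\C$.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed. The divisor of $g=w/(w-1)$ on $C$ is divisible by $m$, so the Kummer class of $g$ comes from $H^1(C,\Z/m)$. Put $V=C^{k+1}_K$, and let $\alpha\in H^{k+1}(V,\Z/m)$ be the exterior product of $k+1$ copies of this class. Its restriction to $K(V)$ is the symbol $(g_0,\dots,g_k)$.

We claim that this symbol has order $m$. If it is killed by $e$, then this already holds over a finitely generated subfield $K_0\subset K$ containing $\lambda$ and the $2m$-th roots of unity. Choose a discrete valuation of $K_0$ which is trivial on $\Q$ and positive on $\lambda$, with residue field $\kappa$. The reduction of $\{P=0\}$ is the integral curve $a^m=w^m(w-1)$. It has the rational parameter $v=a/w$, and $g=(1+v^m)/v^m$ on it. Specializing the symbol, we find
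\[
 e\,(1+v_0^m,\dots,1+v_k^m)=0\quad\text{in }H^{k+1}(\kappa(v_0,\dots,v_k),\Z/m).
\]
Taking successive residues at a root of each $1+v_i^m$ gives $m\mid e$. This proves the claim.

Suppose now that $e\delta_V$ vanishes on $V\setminus W$ for a closed subset $W\subsetneq V$. Then $e\delta_V=z$ in $\CH_0(V_{K(V)},\Z/m)$ for a cycle $z$ on $W_{K(V)}$. As $V$ is smooth and projective, evaluation and corestriction of $\alpha$ define a homomorphism
\[
 \CH_0(V_{K(V)},\Z/m)\longrightarrow H^{k+1}(K(V),\Z/m),
\]
see \cite{Mer08}. It takes $\delta_V$ to $(g_0,\dots,g_k)$. It takes $z$ to $0$, because the residue fields of $W$ have cohomological dimension at most $k$. Hence $m\mid e$.
\end{proof}

\subsection{Chains}

For $r\geq0$ and a non-zero element $s$ of a field containing $\C$, we define
\begin{equation}\label{eq:chain}
 T_r(s)=\Big\{P(a,w)+\sum_{q=1}^r y_{q-1}y_q^m=0\Big\}\subset\A^{r+2},\qquad y_0:=s.
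\end{equation}
This variety is geometrically integral, since its equation has the form $a^m=Q$, where $Q$ has degree $m+1$ in $w$.

\begin{proposition}\label{prop:chains}
Let $K=\C(s_0,\dots,s_k)$ be a rational function field. For all $r_0,\dots,r_k\geq0$, the $K$-variety
\[
 T=T_{r_0}(s_0)\times\dots\times T_{r_k}(s_k)
\]
is $m$-essential.
\end{proposition}

\begin{proof}
We use induction on $\sum r_i$. If this sum is $0$, the statement is Lemma~\ref{lem:curves}. Otherwise we may assume $r:=r_0\geq1$. Put $e_q=(-m)^{r-1-q}$ for $0\leq q\leq r-1$. Extend scalars along the homomorphism $K\to K(t)$ that sends $s_0$ to $t^{e_0}s_0$ and fixes $\C$ and the other $s_i$. In the first factor, substitute $y_q\mapsto t^{e_q}y_q$ for $1\leq q\leq r-1$. Since $e_{q-1}+me_q=0$ and $e_{r-1}=1$, the equation of this factor becomes
\[
 f+t\,y_{r-1}y_r^m=0,
\]
where $f$ is the equation of $T_{r-1}(s_0)\subset\A^{r+1}$.

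We apply Theorem~\ref{thm:step} with $p=r+1$, $u=y_{r-1}$ and with $Z$ a smooth affine open subset of the product of the other factors. The hypersurface $Y=Z\times T_{r-1}(s_0)$ is $m$-essential by induction. So a base change of $T$ is $m$-essential, and hence so is $T$.
\end{proof}

\begin{corollary}\label{cor:fibration}
Let $B_0,\dots,B_k$ be smooth complex curves of positive geometric genus, and let $s_i$ be a rational function on $B_i$ with a simple zero. Let $U$ be a complex variety with a dominant rational map to $B=B_0\times\dots\times B_k$, whose generic fibre is birational to $T_{r_0}(s_0)\times\dots\times T_{r_k}(s_k)$ over $\C(B)$. Then the degree of every uniruling of $U$ is divisible by $m$.
\end{corollary}

\begin{proof}
Let $Y\times\PP^1\dashrightarrow U$ be a uniruling. The induced map to $B$ is constant on the general fibre of $Y\times\PP^1\to Y$, so $\C(B)\subset\C(Y)$. We therefore get a uniruling of the same degree of the generic fibre over $\C(B)$. By Lemma~\ref{lem:essential}, it remains to show that this fibre is $m$-essential.

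Let $K$ and $T$ be as in Proposition~\ref{prop:chains} and put $N=m^{\max r_i}$. The functions $s_0,\dots,s_k$ are local coordinates at some point of $B$. Expanding into power series at this point and substituting $s_i\mapsto\tau^Ns_i$, we obtain an embedding $\C(B)\to K((\tau))$. The substitution $y_q\mapsto\tau^{N/(-m)^q}y_q$ identifies $T_{r_i}(\tau^Ns_i)$ with $T_{r_i}(s_i)$. So the base change of the generic fibre is birational to the constant extension $T_{K((\tau))}$. The latter is $m$-essential by Proposition~\ref{prop:chains} and Lemma~\ref{lem:specialize}(a).
\end{proof}

\section{Degeneration and main results}\label{sec:main}

In this section we degenerate the Fano scheme to a variety as in Corollary~\ref{cor:fibration}. We fix degrees $d=d_1\geq\dots\geq d_c\geq2$ with $c\geq1$ and $2\leq m\leq d-1$, and we assume \eqref{eq:fano}. We write the $n+1$ coordinates of $\PP^n$ as
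\[
 x_0,\dots,x_k,\quad a_0,\dots,a_k,\quad b_2,\dots,b_c,\quad s,\quad w,\quad y_1,\dots,y_r,
\]
where $r=n-2k-c-2$.

On the standard chart of the Grassmannian, every coordinate other than the $x_i$ is a linear form in $x_0,\dots,x_k$. A form $f_h$ of degree $d_h$ then gives one equation of the Fano scheme for each exponent $\alpha$ with $|\alpha|=d_h$, namely the coefficient of $x^\alpha$. We will arrange that in the limit most of these equations simply eliminate a variable.

\subsection{Matching equations with variables}

We call an exponent $\alpha$ with $|\alpha|=d_h$ \emph{$h$-ordinary} if all its entries are at most $d-2$ in case $h=1$, and at most $d_h-1$ in case $h\geq2$. The remaining exponents are $d_h\ee_i$ for all $h$, and in addition $(d-1)\ee_i+\ee_j$ with $i\neq j$ for $h=1$.

Let $\mathcal S$ be the set of pairs $(h,\beta)$ such that $|\beta|=d_h-1$ and $\beta+\ee_0$ is $h$-ordinary. For such a pair, let $\mu(h,\beta)$ be the largest $i\leq\min\supp\beta$ for which $\beta+\ee_i$ is $h$-ordinary. Finally, for $i\neq j$ and for mixed $\alpha$ we put
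\[
 \nu_{ij}=d\,(2^i+2^j),\qquad \nu(\alpha)=\max\{\nu_{ij}:i,j\in\supp\alpha,\ i\neq j\}.
\]
The maximum is attained exactly at the two largest elements of $\supp\alpha$.

\begin{lemma}\label{lem:matching}
With this notation, the following hold.
\begin{enumerate}[label=(\alph*)]
\item For each $h$, the map $(\beta,i)\mapsto\beta+\ee_i$ is a bijection from the pairs with $(h,\beta)\in\mathcal S$ and $0\leq i\leq\mu(h,\beta)$ to the $h$-ordinary exponents.
\item If $(1,\beta)\in\mathcal S$, then $\beta$ is mixed. We have $\nu(\beta+\ee_i)\geq\nu(\beta)$ for all $i$, with equality if $i\leq\mu(1,\beta)$.
\item We have $|\mathcal S|\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $i<\mu(h,\beta)$, then $\beta+\ee_i$ arises from $\beta$ by replacing an entry $0$ with $1$, so it is $h$-ordinary. The inverse of the map in (a) is given by $i=\min\supp\alpha$ and $\beta=\alpha-\ee_i$.

In (b), the entries of $\beta$ are at most $d-2$ and sum to $d-1$, so $\beta$ is mixed. Adding $\ee_i$ with $i\leq\min\supp\beta$ does not change the two largest elements of the support.

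By (b), we have $|\mathcal S|\leq\sum_h\binom{k+d_h-1}{k}-(k+1)$. Moreover
\[
 \binom{k+d_h}{k+1}=\binom{k+d_h-1}{k}+\binom{k+d_h-1}{k+1},
\]
and the last term is at least $k+2$ for $h=1$ and at least $1$ for $h\geq2$. So \eqref{eq:fano} gives $n\geq\sum_h\binom{k+d_h-1}{k}+k+c+1$, which proves (c).
\end{proof}

We assign the elements of $\mathcal S$ to the last $|\mathcal S|$ indices in $\{1,\dots,r\}$, in order of non-decreasing $\mu$. If $(h_q,\beta_q)$ is assigned to $q$, we put $\mu_q=\mu(h_q,\beta_q)$. For the other indices we put $\mu_q=-1$. Then $\mu_1\leq\dots\leq\mu_r$, so for each $i\in\{0,\dots,k\}$ there is an integer $r_i\geq0$ with
\begin{equation}\label{eq:ri}
 \{q:\mu_q<i\}=\{1,\dots,r_i\}.
\end{equation}
We also put $\rho_q=1-(-1/m)^q$. Then $\rho_0=0$, and for $q\geq1$ we have
\begin{equation}\label{eq:rho}
 \rho_q>0,\qquad \rho_{q-1}+m\rho_q=m+1.
\end{equation}

\subsection{The degeneration}

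We work over $\C((t^{1/N}))$, where $N$ is a common denominator of all exponents of $t$ below. Put $\epsilon=0$ if $m=d-1$ and $\epsilon=1$ otherwise. Put $y_0=s$ and $\ell=\sum_i t^ix_i$. Consider the following forms of degree $d$:
\begin{align*}
 A_j&=t^{dj+\epsilon}x_ja_j^{d-1}+\epsilon\,t^{dj}x_j^{d-m}a_j^m\qquad(0\leq j\leq k),\\
 G&=\sum_{i<j}t^{-\nu_{ij}}x_ix_j\big(s^{d-2}-(j+2)x_i^{d-2}-(i+2)x_j^{d-2}\big),\\
 H&=\ell^{\,d-m-1}\Big(\sum_{q=1}^r y_{q-1}y_q^m-w(w-\ell)(w-\lambda\ell)^{m-1}\Big).
\end{align*}
Write $\nu^{(1)}=\nu$ and $\nu^{(h)}=0$ for $h\geq2$, and put
\[
 L_h=\sum_{q\,:\,h_q=h}t^{-\nu^{(h)}(\beta_q)-\rho_q(\mu_q+1/2)}\,x^{\beta_q}y_q.
\]
The equations of our complete intersection are
\begin{equation}\label{eq:family}
 f_1=\sum_{j=0}^kA_j+G+H+L_1,\qquad
 f_h=b_h^{d_h}+s^{d_h}-\sum_{i=0}^kx_i^{d_h}+L_h\quad(h\geq2).
\end{equation}

We rescale the chart of the Grassmannian. For each coordinate $v$ other than the $x_i$, we substitute
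\begin{equation}\label{eq:chart}
 v=\sum_{i=0}^k t^{\omega(v,i)}\,v_i\,x_i.
\end{equation}
The new variables are thus $s_i$, $w_i$, $a_{j,i}$, $b_{h,i}$ and $y_{q,i}$. The weights are
\begin{gather*}
 \omega(s,i)=\omega(b_h,i)=0,\qquad \omega(w,i)=i,\qquad
 \omega(y_q,i)=\rho_q\max\{i,\mu_q+\tfrac12\},\\
 \omega(a_j,j)=0,\qquad \omega(a_j,i)=-\frac{\nu_{ij}+dj+\epsilon}{d-1}\quad(i\neq j).
\end{gather*}
Let $f_{h,\alpha}$ be the coefficient of $x^\alpha$ in $f_h$ after the substitution \eqref{eq:chart}. By its \emph{order} we mean the lowest power of $t$ that occurs, and by its \emph{initial form} the coefficient of that power.

\begin{proposition}\label{prop:initial}
The polynomials $f_{h,\alpha}$ have the following initial forms.
\begin{enumerate}[label=(\roman*)]
\item For $h=1$ and $\alpha=d\ee_i$, with $y_{0,i}:=s_i$:
\[
 P(a_{i,i},w_i)+\sum_{q=1}^{r_i}y_{q-1,i}\,y_{q,i}^m.
\]
\item For $h=1$ and $\alpha=(d-1)\ee_i+\ee_j$ with $i\neq j$:
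\[
 a_{j,i}^{d-1}+s_i^{d-2}-(j+2).
\]
\item For $h\geq2$ and $\alpha=d_h\ee_i$:
\[
 b_{h,i}^{d_h}+s_i^{d_h}-1.
\]
\item For $h=h_q$ and $\alpha=\beta_q+\ee_i$ with $i\leq\mu_q$: the sum of $y_{q,i}$ and a polynomial in the variables $s_j$ and $b_{h',j}$.
\end{enumerate}
Every pair $(h,\alpha)$ occurs exactly once in this list.
\end{proposition}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:matching}(a). We go through the summands of \eqref{eq:family}.

\smallskip
\textbf{The forms $L_h$.} The summand with index $q$ contributes $y_{q,i}$ to the exponent $\alpha=\beta_q+\ee_i$, with order
\[
 -\nu^{(h)}(\beta_q)+\rho_q\max\{i-\mu_q-\tfrac12,\,0\}.
\]
By Lemma~\ref{lem:matching}(b) and \eqref{eq:rho}, this equals $-\nu^{(h)}(\alpha)$ if $i\leq\mu_q$ and is strictly larger otherwise. For $h\geq2$, all other terms of $f_h$ have order $0$. This proves (iii), and (iv) for $h\geq2$.

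\smallskip
\textbf{Mixed exponents in $f_1$.} Let $\alpha$ be mixed. We show that all terms have order at least $-\nu(\alpha)$ and determine those for which equality holds. All terms of $H$ have non-negative order, so they play no role.

The summand of $G$ with indices $i,j$ has order $-\nu_{ij}$ and contributes only if $i,j\in\supp\alpha$. So $G$ contributes a polynomial in $s_0,\dots,s_k$ in order $-\nu(\alpha)$ and nothing in lower order. For $\alpha=(d-1)\ee_i+\ee_j$, this polynomial is $s_i^{d-2}-(j+2)$.

The first summand of $A_j$ contributes to $\alpha=\ee_j+\gamma$, where $|\gamma|=d-1$, with order
\[
 \frac{\gamma_j}{d-1}\,(dj+\epsilon)+\sum_{i\neq j}\frac{\gamma_i}{d-1}\,(-\nu_{ij}).
\]
This is a convex combination of pairwise distinct numbers, and those that occur with non-zero weight are at least $-\nu(\alpha)$. It equals $-\nu(\alpha)$ if and only if $\gamma=(d-1)\ee_i$ for some $i\neq j$. In that case the contribution is $a_{j,i}^{d-1}$.

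The second summand of $A_j$ is present only if $m\leq d-2$. Its contribution to $\alpha$ has order at least
\[
 dj-\frac{m}{d-1}\big(\nu(\alpha)+dj+1\big)\geq-\frac{d-2}{d-1}\big(\nu(\alpha)+1\big)>-\nu(\alpha),
\]
because $\nu(\alpha)>d-2$. This proves (ii), and (iv) for $h=1$.

\smallskip
\textbf{The exponent $d\ee_i$ in $f_1$.} The coefficient of $x_i^d$ is the value at $x=\ee_i$. The forms $G$, $L_1$ and $A_j$ for $j\neq i$ vanish there. The form $A_i$ gives $t^{di}a_{i,i}^m$ up to higher order.

In $H$, we have $\ell=t^i$ and $w=t^iw_i$, so the part involving $w$ gives $-t^{di}w_i(w_i-1)(w_i-\lambda)^{m-1}$. By \eqref{eq:ri} and \eqref{eq:rho}, the monomial $y_{q-1}y_q^m$ has order $(m+1)i$ if $q\leq r_i$, and strictly larger order if $q>r_i$. The factor $\ell^{d-m-1}$ raises these orders by $(d-m-1)i$. This proves (i).
\end{proof}

Let $U$ be the complex affine scheme defined by the initial forms (i)--(iv).

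\begin{proposition}\label{prop:special}
Assume that $d\geq4$, or $k\geq3$, or $c\geq2$. Then $U$ has an irreducible component $U_0$ such that
\begin{enumerate}[label=(\alph*)]
\item the differentials of the forms \textup{(i)--(iv)} are linearly independent at the generic point of $U_0$;
\item the degree of every uniruling of $U_0$ is divisible by $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $i$. The equations (ii) and (iii) with this index define a curve $\Gamma_i$ in the variables $s_i$, $(a_{j,i})_{j\neq i}$ and $(b_{h,i})_h$. It is finite and flat over the $s_i$-line, and \'etale over $s_i=0$. Let $B_i$ be the normalization of an irreducible component of $\Gamma_i$. Then $s_i$ has a simple zero on $B_i$.

Moreover, $B_i$ has positive genus, because it dominates the following curve of positive genus:
\begin{itemize}
\item the curve $a^{d-1}+s^{d-2}=j+2$ for any $j\neq i$, if $d\geq4$;
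\item the curve $z^2=\prod_{j\in J}(j+2-s)$ for any set $J$ of three indices different from $i$, if $d=3$ and $k\geq3$;
\item the curve $b^3+s^3=1$, if $d=d_2=3$;
\item the curve $z^2=(j+2-s)(1-s^2)$ for any $j\neq i$, if $d=3$ and $d_2=2$.
\end{itemize}
Here $z$ is the product of the corresponding square roots.

The equations (iv) eliminate exactly the variables $y_{q,i}$ with $q>r_i$, and these occur in no other equation. Thus $U$ maps to $\Gamma_0\times\dots\times\Gamma_k$, with fibres defined by the equations (i). Its fibre over the generic point of $B=B_0\times\dots\times B_k$ is the integral variety
\[
 T_{r_0}(s_0)\times\dots\times T_{r_k}(s_k).
\]
The closure $U_0$ of this fibre is a component of $U$. It satisfies (b) by Corollary~\ref{cor:fibration}.

For (a), differentiate the equations (i), (ii), (iii) and (iv) with respect to $a_{i,i}$, $a_{j,i}$, $b_{h,i}$ and $y_{q,i}$ ($q>r_i$), respectively. The resulting square matrix is triangular. Its determinant is a non-zero constant times a monomial in the $a_{j,i}$ and $b_{h,i}$, and none of these variables vanishes identically on $U_0$.
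\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:hyper} and~\ref{thm:ci}]
Let $d=d_1$ be the largest degree, and suppose that $F_k(X)$ has a uniruling of degree $D$. Then \eqref{eq:fano} holds by Section~\ref{sec:fano}. Fix $m$ with $2\leq m\leq d-1$. We show that $m\mid D$.

Add an element of $t^M\C[[t]]$ to each coefficient of the forms \eqref{eq:family}, including the zero coefficients, in such a way that all coefficients become algebraically independent over $\Q$. For $M\gg0$, this does not change the initial forms in Proposition~\ref{prop:initial}. Let $X_t$ be the complete intersection defined by the new forms.

The fields $\C$ and $\overline{\C((t))}$ are algebraically closed and have the same infinite transcendence degree over $\Q$. So there is an isomorphism between them that takes the coefficients of $X$ to those of $X_t$. Hence $F_k(X_t)$ is smooth and geometrically integral. After replacing $N$ by a multiple, it has a uniruling of degree $D$ over $\C((t^{1/N}))$.

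Let $R=\C[[t^{1/N}]]$. Divide each equation $f_{h,\alpha}$ of $F_k(X_t)$ by the lowest power of $t$ that occurs in it. The resulting polynomials define an affine $R$-scheme $\mathcal U$, whose generic fibre is an open subset of $F_k(X_t)$ and whose special fibre is $U$. The hypotheses of either theorem allow us to apply Proposition~\ref{prop:special}. By part (a), the scheme $\mathcal U$ is smooth over $R$ at the generic point of $U_0$. Its local ring there is a discrete valuation ring of the function field of $F_k(X_t)$, with residue field $\C(U_0)$, and $\dim U_0=\dim F_k(X_t)$.

By Lemma~\ref{lem:matsusaka}, the integer $D$ is a combination of degrees of unirulings of $U_0$. Proposition~\ref{prop:special}(b) now gives $m\mid D$. Thus $\operatorname{lcm}(1,\dots,d-1)$ divides $D$.

In particular, every uniruling of $F_k(X)$ has even degree. So $F_k(X)$ is not ruled, and by Lemma~\ref{lem:retract} it is neither retract rational nor stably rational.
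\end{proof}

\begin{remark}\label{rem:cubic}
For lines and planes on cubic hypersurfaces, the degeneration exists and Proposition~\ref{prop:initial} still holds. However, $B_i$ is then obtained from the $s_i$-line by extracting the square roots of only one or two linear polynomials, so it is rational. A uniruling of $U_0$ need not lie in the fibres over $B$, and our argument gives no conclusion.
\end{remark}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ26}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CT02]{CT02}
J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O.~Gabber, Enseign. Math. \textbf{48} (2002), 127--146.

\bibitem[CT18]{CT18}
J.-L.~Colliot-Th\'el\`ene, \emph{Non rationalit\'e stable d'hypersurfaces cubiques sur des corps non alg\'ebriquement clos}, in: $K$-Theory, Proceedings of the International Colloquium (Mumbai, 2016), Hindustan Book Agency, 2018.

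\bibitem[DM98]{DM98}
O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[EGFS25]{EGFS25}
P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[Fia26]{Fia26}
E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[Ful98]{Ful98}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Hot26]{Hot26}
J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Kol95]{Kol95}
J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[LS25]{LS25}
J.~Lange and S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, Forum Math. Pi \textbf{13} (2025), e25.

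\bibitem[LZ25]{LZ25}
J.~Lange and G.~Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem[Mat68]{Mat68}
T.~Matsusaka, \emph{Algebraic deformations of polarized varieties}, Nagoya Math. J. \textbf{31} (1968), 185--245.

\bibitem[Mer08]{Mer08}
A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. London Math. Soc. \textbf{78} (2008), 51--64.

\bibitem[NO22]{NO22}
J.~Nicaise and J.~C.~Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem[Ohm83]{Ohm83}
J.~Ohm, \emph{The ruled residue theorem for simple transcendental extensions of valued fields}, Proc. Amer. Math. Soc. \textbf{89} (1983), 16--18.

\bibitem[Sch19]{Sch19}
S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Tot16]{Tot16}
B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

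\bibitem[Voi17]{Voi17}
C.~Voisin, \emph{On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\end{thebibliography}

\end{document}
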